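\documentclass[a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb}

\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ee}{\varepsilon}
\newcommand{\la}{\Lambda}
\newcommand{\pa}{\partial}
\newcommand{\XX}{\mathcal X}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\EE}{\mathcal E}
\DeclareMathOperator{\dv}{div}
\def\eop{{\ \vrule height 3pt width 3pt depth 0pt}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Singularities in porous media with fractional diffusion]{Finite energy singularities in porous media with super-critical diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Flows in porous media, fractional diffusion, blow up}

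\begin{abstract}
We consider the temperature of an incompressible fluid that obeys Darcy's law, with diffusion $\nu(-\Delta)^{\alpha/2}$, in $\RR^N$ or $\TT^N$, $N\geq2$. For every super-critical exponent $0\leq\alpha<1$ we construct a smooth solution of finite energy whose gradient blows up in finite time. It is driven by an arbitrarily small source which is smooth in space and time, also across the singular time, and it stays bounded in any prescribed space $C^\beta$ with $\beta<1-\alpha$. For $\alpha$ below a positive threshold depending only on $N$, we obtain blow up from smooth data with no source at all.
\end{abstract}

\maketitle

\section{Introduction}

A liquid that filters through a porous medium moves with a velocity $v$ proportional to the force acting on it, which here consists of pressure and buoyancy. With the physical constants normalized, the temperature $T$ of such a liquid satisfies
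\begin{eqnarray}
&&\pa_tT+v\cdot\nabla T+\nu\la^\alpha T=f,\label{eq}\\
&&v=-(\nabla p+Te_N),\qquad \dv v=0,\label{darcy}
\end{eqnarray}
where $\la=(-\Delta)^{1/2}$, $\nu\geq0$ and $f$ is a heat source. The domain $\Omega$ is $\RR^N$ or $\TT^N=\RR^N/2\pi\mathbb Z^N$, with $N\geq2$. As in \cite{ccgo}, this system is called DPM, and the exponents $\alpha>1$, $\alpha=1$, $\alpha<1$ are called sub-critical, critical and super-critical. A function is \emph{smooth} if it is $C^\infty$ in time with values in $H^\infty=\bigcap_kH^k(\Omega)$. Smooth solutions have finite energy and are determined by their initial data.

In \cite{ccgo} Castro, C\'ordoba, Gancedo and Orive prove global regularity for $\nu>0$, $f=0$ and $\alpha\geq1$. The critical case follows the methods of \cite{cv,knv}; see also \cite{yy}, and \cite{ctv} for the critical quasi-geostrophic equation with a source. For $\alpha<1$ they obtain local solutions, and global ones for small data; see also \cite{xue}. The singular solutions of \cite{ccgo} have infinite energy. Whether a smooth super-critical solution of finite energy can break down was left open.

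For $\nu=0$ this question has now been answered. In \cite{cm} C\'ordoba and Mart\'inez-Zoroa produce a singularity in $\RR^2$, with a source in $L^\infty_tC^\infty_x$, from a cascade of oscillatory layers in which each layer amplifies the next. In \cite{abc} Alp\"oge, Buckmaster and Coiculescu obtain a source which is also smooth in time, in $\TT^2$. Zheng \cite{zheng} and Dai \cite{dai} then remove the source in $\TT^2$, using an upper bound for the Hessian of the pressure in the manner of \cite{oe}. For dissipative fluids, forced singularities have been constructed for the hypodissipative Navier--Stokes equations \cite{cmz} and for the Navier--Stokes equations \cite{ons}. We know of no earlier finite energy singularity for DPM with $\nu>0$ and $\alpha>0$, with or without a smooth source.

To see what the diffusion changes, write \eqref{darcy} as $v=MT$, where $M$ is the Fourier multiplier with symbol
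$$
m(\xi)=-e_N+\frac{\xi_N\,\xi}{|\xi|^2}.
$$
Near a stagnation point of a solution $\bar T$, a wave with wave vector $\lambda\xi$ and gradient $b\xi$ evolves to leading order by
\begin{equation}\label{ray}
\dot\xi=-(\nabla\bar v)^T\xi,\qquad \dot b=-\big(m(\xi)\cdot\nabla\bar T\big)\,b
\end{equation}
(see \cite{fv,cm}), provided that the damping $\nu\lambda^\alpha$ is negligible. If $\nabla\bar T=Ae_N$, the growth rate is at most $A$, so we need $\lambda^\alpha\ll A$. Since the temperature is bounded, $A$ is at most the frequency of the previous layer. Thus each frequency is at most a fixed power of the previous one, and this power tends to $1$ as $\alpha\to1$. The inviscid constructions rely on a much wider separation of scales. In our regime the mean flow created by a wave is too rough to be put into the source, and it can displace the wave by many wavelengths.

In section 2 we collect some estimates for analytic functions. In section 3 we construct exact solutions consisting of a background and one amplified wave. The mean flow is absorbed in the coordinates, as in the Lagrangian mean theory of \cite{am}, and the resulting system is solved by a Cauchy--Kovalevskaya argument. As in \cite{gre}, the quadratic errors are harmless because twice the growth rate of the wave exceeds the largest growth rate of the background.

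In section 4 we prove that, \emph{for every $0\leq\alpha<1$, DPM has a smooth solution that blows up in finite time under an arbitrarily small smooth source} (theorem \ref{forced}). This covers the whole super-critical range. The solution can be kept bounded in $C^\beta$ for any given $\beta<1-\alpha$, which is the exponent of the regularity criterion of Constantin and Wu for the quasi-geostrophic equation \cite{cw}. We follow the cascade strategy of \cite{cm}, with a different step. The new wave keeps its direction while it grows, and an auxiliary wave turns it to the vertical only at the end.

In section 5 we prove that \emph{there is $\alpha_0(N)>0$ such that for $0\leq\alpha<\alpha_0$ the blow up occurs with $f=0$} (theorem \ref{unforced}). For this we solve DPM backward in time, against the diffusion. The one-sided pressure bound, the asymmetric wave profile and the displacement identity used for this purpose come from \cite{oe,zheng,dai}. The number $\alpha_0$ is small, and the problem without source remains open for $\alpha_0\leq\alpha<1$.

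\section{Analytic estimates}

From now on $0\leq\alpha<1$. Constants $C$, and those implicit in $O(\cdot)$ and $\simeq$, may depend on $N,\alpha,\nu$. The parameter $P$ is large in terms of $N,\alpha,\nu$. We write $a\lesssim b$ for $a\leq P^Cb$, and \emph{exponents of $P$ depend only on $N$}. The small parameter $\ee$ satisfies $\ee\leq P^{-C_0}$, where $C_0=C_0(N)\geq3$ is fixed after the exponents implicit in $\lesssim$. Matrices carry the operator norm and $(\nabla v)_{ik}=\pa_kv_i$. The strip of width $r$ is $\{|{\rm Im}\,y|<r\}$. In holomorphic extensions $|\xi|^2$ means $\xi\cdot\xi$.

Let $\mathcal D$ be a product of at most $N+1$ lines or circles of length at least $1$, and put $g_h=g(\cdot+h)$. For $0<r\leq1$, let $\XX_r$ be the space of holomorphic functions in the strip of width $r$ with
$$
\|g\|_r=\sup_{|h|<r}\|g_h\|_{H^{N+3}(\mathcal D)}<\infty\qquad(h\hbox{ complex}).
$$
It is an algebra and its norm controls the supremum in the strip. For $r'<r$, Cauchy's estimate and the tame product estimate in $H^{N+3}$ give
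\begin{equation}\label{cauchy}
\|\pa g\|_{r'}\leq\frac{C\|g\|_r}{r-r'},\qquad
\|\pa g\,\pa\tilde g\|_{r'}\leq\frac{C\|g\|_r\|\tilde g\|_r}{r-r'}.
\end{equation}

For a bounded operator $\LL$ on $L^2(\mathcal D)$ and real $h$, define its translate by $\LL_hg_h=(\LL g)_h$. We call $\LL$ \emph{admissible with bound $K$} if $\LL_h$ extends holomorphically to $|h|<2$ with norm at most $K$. The commutators of $\LL_h$ with derivatives are derivatives in $h$, so in this case $\|\LL g\|_r\leq CK\|g\|_r$ for all $r\leq1$. Bounded Fourier multipliers are admissible, and so is multiplication by a bounded holomorphic function in the strip of width $2$.

Suppose that the propagator $\Phi(t,t')$ of $\pa_tg=\LL(t)g$ on an interval $J$ has norm at most $K\EE(t)/\EE(t')$ in $L^2$, in a given direction of time. Duhamel's formula shows that
\begin{equation}\label{duh}
K|J|\sup_{t,\,|h|<2}\|\LL_h(t)-\LL(t)\|\leq\tfrac12\quad\Longrightarrow\quad
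\Phi(t,t')\hbox{ is admissible with bound }2K\frac{\EE(t)}{\EE(t')}.
\end{equation}

We use the following form of the theorem of Nirenberg and Nishida \cite{nis}. The unknown $U$ lies in a closed subspace of a product of spaces $\XX_r$.

\begin{lemma}\label{ck}
Let $J=[t_0,t_1]$. Let $\KK(t,t',U)$ be continuous, holomorphic in $U$, and such that
$$
\|\KK(t,t',U)\|_{r'}\leq\frac{\delta}{r-r'}\qquad\hbox{for }\|U\|_r<2,\quad \tfrac12\leq r'<r\leq1.
$$
If $\delta|J|\leq1/64$, the Picard iterates starting from $0$ converge to a solution of $U(t)=\int_{t_0}^t\KK(t,t',U(t'))\,dt'$ with $\|U(t)\|_{1/2}\leq32\delta|J|$.
\end{lemma}

\noindent{\bf Proof.} We may assume $J=[0,1]$. By Cauchy's estimate $\KK$ is Lipschitz on the unit ball with constant $\delta/(r-r')$. Put $d_j(t,r)=\frac78+2^{-j-3}-r-\frac t4$. We claim that
$$
\|U_{j+1}(t)-U_j(t)\|_r\leq\delta(16\delta)^j/d_j(t,r)\qquad\hbox{where }d_j>0.
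$$
This is clear for $j=0$. Assume it up to $j$. Where $d_{j+1}>0$ we have $d_i\geq2^{-i-4}$ for $i\leq j$, so $U_j$ and $U_{j+1}$ have norm at most $32\delta<1$. Using the intermediate radius $r+\frac12d_{j+1}(t',r)$ we get
$$
\|U_{j+2}(t)-U_{j+1}(t)\|_r\leq\int_0^t\frac{4\delta^2(16\delta)^j}{d_{j+1}(t',r)^2}\,dt'\leq\frac{\delta(16\delta)^{j+1}}{d_{j+1}(t,r)}.
$$
Hence the iterates converge uniformly for $r=3/5$, and we can pass to the limit for $r=1/2$.\quad\eop

\smallskip

Next we write the two nonlocal operators of DPM in the coordinates $x=X(y)$. Let $B=(\nabla X)^{-1}$ and $Q=\nabla\Delta^{-1}\dv$, with $Q=0$ on constants. Define
\begin{gather}
\Pi_B=I-B^TQ\,(QBB^TQ+I-Q)^{-1}QB,\label{pi}\\
\la_XW(y)=c_{N,\alpha}\int_{\RR^N}\varrho_X(y,y')\frac{W(y)-W(y+y')}{|y'|^{N+\alpha}}\,dy',\qquad
\varrho_X=\Big|\int_0^1\nabla X(y+sy')\frac{y'}{|y'|}\,ds\Big|^{-N-\alpha}.\label{lax}
\end{gather}
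Here $c_{N,\alpha}$ is the constant in the integral formula for $\la^\alpha$, and $\la_X=I$ if $\alpha=0$. We always have $QB\Pi_B=0$. For real $B$, $\Pi_B$ is the orthogonal projection onto the fields with $\dv(Bu)=0$; compare \cite{zheng}. If $X$ is a volume preserving diffeomorphism, then
\begin{equation}\label{conj}
(MT)\circ X=-\Pi_B(e_N\,T\circ X),\qquad(\la^\alpha T)\circ X=\la_X(T\circ X).
\end{equation}

\begin{lemma}\label{coef}
Let $\bar X$ be a diffeomorphism such that $\bar X$ and $\bar X^{-1}$ have Lipschitz constants $\lesssim1$. Assume that $\bar X$ is holomorphic with $|\nabla^2\bar X|\lesssim\ee$ in the strip of width $4$. In \eqref{pi}, let $Q$ be any Fourier multiplier which is an orthogonal projection.
\begin{itemize}
\item[i)] For $|h|<2$, the translates of $\bar B$, $\varrho_{\bar X}(\cdot,y')$ and $\Pi_{\bar B}$ differ from these operators by $\lesssim\ee$ in the operator norm of $L^2$. In particular they are admissible with bound $\lesssim1$.
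\item[ii)] If $X=\bar X+Y$ with $\|\nabla Y\|_r\lesssim\ee$, then $B-\bar B$, $(\varrho_X-\varrho_{\bar X})(\cdot,y')$ and $\Pi_B-\Pi_{\bar B}$ have norm $\lesssim\ee$ as operators on $\XX_r$, and they are holomorphic in $\nabla Y$.
\item[iii)] If moreover $Y$ is real and $r=1/2$, then $X$ is a diffeomorphism, and $X^{-1}$ is holomorphic with gradient $\lesssim1$ in a strip of width $P^{-C}$.
\end{itemize}
The bounds are uniform in $y'$.
\end{lemma}

\noindent{\bf Proof.} The self-adjoint operator $Q\bar B\bar B^TQ+I-Q$ is bounded below by $P^{-C}$. So is the length of the vector in the definition of $\varrho_{\bar X}$, which equals $|\bar X(y+y')-\bar X(y)|/|y'|$. A complex translation changes $\nabla\bar X$ by $\lesssim\ee$. Neumann and binomial series give i), and also the admissibility of $(Q\bar B\bar B^TQ+I-Q)^{-1}$. The same series, now in the algebra of operators on $\XX_r$, give ii). In iii), $X$ is a small Lipschitz perturbation of $\bar X$, and $\nabla X$ differs by $\lesssim\ee$ from its value at the nearest real point. The holomorphic inverse function theorem then applies.\quad\eop

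\section{Oscillatory solutions}

In this section $f=0$. We call $T$ \emph{symmetric} if $T(-x)=-T(x)$ and $T$ is even in each $x_i$ with $1<i<N$. Then $v(0,t)=0$.

Let $\bar T$ be a symmetric smooth solution on $J=[t_0,t_1]$, where $|J|=\Gamma/A$ and $\Gamma\geq1$, and let $\bar v=M\bar T$. We assume that
\begin{equation}\label{B1}
\bar T,\bar v\hbox{ are holomorphic and }|\nabla^2\bar T|+|\nabla^2\bar v|\leq A\mu\hbox{ in the strip of width }1/\mu.
\end{equation}
We also assume that, for real $x$,
\begin{equation}\label{B2}
|\nabla\bar v|\leq A\vartheta,\qquad|\nabla\bar T|\leq A(1+\vartheta),\qquad|\nabla\bar T(0,t)-Ae_N|\leq A\vartheta,
\end{equation}
where $\vartheta(t)=\Gamma^{-2}+5e^{-A(t_1-t)}$. Darcy's law gives $\pa_i\bar T=\pa_N\bar v_i-\pa_i\bar v_N$ for $i<N$, so these derivatives are at most $2A\vartheta$.

Let $\omega=e_1$ or $\omega=e_N-2e_1$. When $\Gamma=1$ we also allow $\omega=e_N$. Put
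$$
\sigma_0=1-\omega_N^2/|\omega|^2,\qquad E(t)=e^{-\sigma_0A(t_1-t)}.
$$
Given $A'\geq A$, let $(\xi,b)$ solve \eqref{ray}, with coefficients evaluated at $x=0$ and with $\xi(t_0)=\omega$, $b(t_0)=A'E(t_0)$.

For an integer $P$, define the odd, $2\pi P$-periodic profile $\phi$ by
$$
\phi'(\theta)=\frac{e^{P^2(\cos(\theta/P)-1)}-c_P}{1-c_P},
$$
where $c_P=O(1/P)$ is the mean of the exponential. Then $-C/P\leq\phi'\leq1=\phi'(0)$ on $\RR$, and $|\phi'|\leq C$ in the strip of width $2$. For $0<\ell\leq1$ we use the envelope $\chi(y)=e^{-|y|^2/2}$ if $\Omega=\RR^N$, and $\chi(y)=\exp(\ell^{-2}\sum_i(\cos\ell y_i-1))$ if $\Omega=\TT^N$. In both cases $0<\chi\leq1=\chi(0)$ at real points, and $|\chi_h(y)|\leq Ce^{-|y|^2/C}$ for $|h|<2$. Here $|y|$ is the distance to the origin in $\Omega/\ell$.

\begin{proposition}\label{wave}
Let $\Gamma\leq P$, $\ee\leq P^{-C_0}$, $\lambda\in P\mathbb N$ and
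\begin{equation}\label{small}
\mu\ell\leq\ee,\qquad A'\leq\ee A\lambda\ell,\qquad\nu\lambda^\alpha\leq\ee A.
\end{equation}
Then $b\simeq A'E$, $|\xi|\simeq1$, and there is a symmetric smooth solution $\bar T+T'$ on $J$ with
\begin{equation}\label{seed}
T'(x,t_0)=\lambda^{-1}b(t_0)\,\chi(x/\ell)\,\phi(\lambda\omega\cdot x).
\end{equation}
With $v'=MT'$, it has the following properties.
\begin{itemize}
\item[i)] There is a function $q(x,t)$ with $-C/P\leq q\leq1=q(0,t)$ such that, for real $x$,
$$
|\nabla T'-bq\,\xi|+|\nabla v'-bq\,m(\xi)\otimes\xi|\leq\ee^{1/3}b.
$$
\item[ii)] $T'$ and $v'$ are holomorphic in the strip of width $\ee/\lambda$, where $|\nabla^jT'|+|\nabla^jv'|\leq\ee^{-1/2}b\lambda^{j-1}$ for $j=0,1,2$. Moreover $\|T'\|_{H^k}\leq C_k\,b\,(\lambda/\ee)^k$ for all $k\geq0$.
\end{itemize}
\end{proposition}

\noindent{\bf Proof.} We measure $x$, $t$ and $T$ in the units $\ell$, $1/A$ and $A\ell$. Then $A=\ell=1$, $|J|\leq P$, and the frequency is $\kappa=\lambda\ell$. Keeping the names of the rescaled quantities, \eqref{small} becomes
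$$
\kappa^{-1}\leq a:=A'/\kappa\leq\ee,\qquad\nu\kappa^\alpha\leq\ee,
$$
and $|\nabla^2\bar T|+|\nabla^2\bar v|\leq\ee$ in the strip of width $1/\ee$.

\smallskip
\emph{Step 1: the background.} Let $\bar X$ be the flow of $\bar v$ starting at $t_0$, and let $\bar G=\nabla\bar T\circ\bar X$. The function $\vartheta_1=\Gamma^{-1}+e^{-(t_1-t)}$ satisfies $\vartheta+\int_{t_0}^t\vartheta\leq10\vartheta_1$ and $\int_J\vartheta_1\leq2$. By Gronwall's inequality, at real points,
$$
|\nabla\bar X-I|+|\bar B-I|\leq C\vartheta_1 .
$$
In a strip of fixed width we have $|\nabla\bar v|\leq\vartheta+C\ee$. Hence $\bar X$ extends to the strip of width $4$. There $\nabla\bar X$, $\bar G$ and $\nabla\bar v\circ\bar X$ are bounded by $C$ and have gradients $\lesssim\ee$. So lemma \ref{coef} applies.

Put $\sigma(y,t)=-m(\bar B^T\omega)\cdot\bar G$. We have $\xi=\bar B(0,t)^T\omega$ and $\dot b=\sigma(0,t)b$. At real points $\sigma=\sigma_0\bar G_N+O(\vartheta_1)$, so
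$$
\sigma(y,t)\leq\sigma_0+C\vartheta_1,\qquad\sigma(0,t)=\sigma_0+O(\vartheta_1).
$$
In particular $b\simeq A'E$. Consider the three linear equations
\begin{equation}\label{lin}
\pa_tw=\sigma w,\qquad\pa_tz=\bar G\cdot\Pi_{\bar B}(ze_N),\qquad\pa_tY=(\nabla\bar v\circ\bar X)Y.
\end{equation}
For $t\geq t'$ their propagators are bounded in $L^2$ by
\begin{equation}\label{prop}
C\frac{E(t)}{E(t')},\qquad Ce^{t-t'}\leq C\frac{E(t)^2}{E(t')^2},\qquad C,
\end{equation}
respectively. For the second one we used $\|\Pi_{\bar B}\|\leq1$, $|\bar G|\leq1+\vartheta$, and the fact that $2\sigma_0\geq1$ unless $\Gamma=1$. By \eqref{duh} the bounds \eqref{prop} also hold in $\XX_r$. The third propagator is multiplication by a matrix, and it has the same bound for the norm $\|Y\|_r+\|\nabla Y\|_r$.

\smallskip
\emph{Step 2: the system.} We add a variable $\theta\in\RR/2\pi P\mathbb Z$, denote by $\langle\cdot\rangle$ the mean in $\theta$, and put $\nabla_\sharp=\nabla_y+\kappa\omega\pa_\theta$. In \eqref{pi} we now take the operator $Q$ built from $\nabla_\sharp$. At the frequency $(k,j)$, $j\in P^{-1}\mathbb Z$, its symbol is the projection onto $k+\kappa j\omega$. In \eqref{lax} we replace $W(y+y')$ by $W(y+y',\theta+\kappa\omega\cdot y')$. Under the restriction
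$$
W^\flat(y)=W(y,\kappa\omega\cdot y)
$$
these operators become the original ones, as one sees by expanding in $\theta$. The restriction preserves periodicity in $y$ because $\lambda\omega\in P\mathbb Z^N$.

The unknowns are $w(y,\theta,t)$ with $\langle w\rangle=0$, $z(y,t)$ and $Y(y,t)$. Put
$$
X=\bar X+Y,\qquad W=w+z,\qquad u=-\Pi_B(we_N),\qquad u_0=-\Pi_B(ze_N).
$$
Since $B$ does not depend on $\theta$, neither does $u_0$, and $\langle u\rangle=0$. We solve
\begin{eqnarray}
&&\pa_tX=\bar v(X)+u_0,\label{sysX}\\
&&\pa_tW+Bu\cdot\nabla_\sharp W+(u+u_0)\cdot\nabla\bar T(X)+\nu\la_XW=0,\label{sysW}
\end{eqnarray}
with $Y=z=0$ and $w=\kappa^{-1}b\chi\phi$ at $t=t_0$. The mean velocity $u_0$ moves the coordinates, and therefore it does not appear in the transport term of \eqref{sysW}. We write
$$
w=\kappa^{-1}b(t)\chi(y)\phi(\theta)+aE\tilde w,\qquad z=\ee^{1/2}aE^2\tilde z,\qquad Y=\ee\tilde Y,
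$$
and we give $U=(\tilde w,\tilde z,\tilde Y)$ the norm $\|\tilde w\|_r+\|\tilde z\|_r+\|\tilde Y\|_r+\|\nabla\tilde Y\|_r$.

\smallskip
\emph{Step 3: estimates.} Let $\|U\|_r<2$ and $r'<r$. Lemma \ref{coef} gives
$$
\|w\|_r+\|u\|_r\lesssim aE,\qquad\|z\|_r+\|u_0\|_r\lesssim\ee^{1/2}aE^2.
$$
Expanding in powers of $Y$ we find $\|\nabla\bar T(X)-\bar G\|_r\lesssim\ee$. In the same way, $\bar v(X)-\bar v(\bar X)-\nabla\bar v(\bar X)Y$ and its gradient have norm $\lesssim\ee^2$.

Let $Q^0$ be the constant projection onto $\omega$. For $j\neq0$ the symbol of $Q-Q^0$ is bounded by $CP|k|/\kappa$. Replacing $Q$ by $Q^0$ in \eqref{pi} turns $-\Pi_{\bar B}e_N$ into $m(\bar B^T\omega)$. By the resolvent identity, the difference of the two projections is a finite sum of terms $\LL_1(Q-Q^0)\LL_2$, where $\LL_1,\LL_2$ are admissible and commute with translations in $\theta$. Hence
\begin{equation}\label{symb}
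\|u-m(\bar B^T\omega)w\|_{r'}\lesssim\frac{\ee aE}{r-r'}.
\end{equation}

Since $\nabla_\sharp\cdot(Bu)=0$ and $\langle Bu\rangle=0$, the factor $\kappa$ disappears from the transport term:
$$
Bu\cdot\nabla_\sharp W=Bu\cdot\nabla_yW-\big(\dv_y\pa_\theta^{-1}(Bu)\big)\,\pa_\theta w.
$$
The operator $\pa_\theta^{-1}$ has norm at most $P$, so \eqref{cauchy} gives
$$
\|Bu\cdot\nabla_\sharp W\|_{r'}\lesssim\frac{a^2E^2}{r-r'}.
$$
The difference in the numerator of \eqref{lax}, for a function $g$, has $\XX_{r'}$ norm at most $C\min(1,\kappa|y'|)\|g\|_r/(r-r')$. Since $\alpha<1$ we can integrate in $y'$, and we obtain
$$
\|\nu\la_Xg\|_{r'}\lesssim\frac{\nu\kappa^\alpha\|g\|_r}{r-r'}\leq\frac{\ee\|g\|_r}{r-r'}.
$$
Finally, $(\pa_t-\sigma)(\kappa^{-1}b\chi\phi)=(\sigma(0,t)-\sigma)\kappa^{-1}b\chi\phi$ has norm $\lesssim\ee aE$, because $|\nabla\sigma|\lesssim\ee$ and $\chi$ has Gaussian decay.

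Now separate \eqref{sysW} into its oscillating part and its mean. The estimates above show that $aE\tilde w$, $z$ and $Y$ must solve the three equations \eqref{lin}, with zero data and with sources of norm
$$
\lesssim\frac{\ee aE}{r-r'},\qquad\lesssim\frac{\ee aE^2}{r-r'},\qquad\lesssim\frac{\ee^{3/2}}{r-r'},
$$
respectively. The last bound includes the gradient of the source. We apply Duhamel's formula with \eqref{prop} and divide by $aE$, $\ee^{1/2}aE^2$ and $\ee$. This gives an equation for $U$ of the form in lemma \ref{ck}, with $\delta\lesssim\ee^{1/2}$. So there is a solution with
\begin{equation}\label{U}
\|U(t)\|_{1/2}\lesssim\ee^{1/2}.
\end{equation}
The iteration preserves reality, oddness under $(y,\theta)\mapsto(-y,-\theta)$, and the reflection symmetries in $y_i$ for $1<i<N$. In particular $X(0,t)=0$.

\smallskip
\emph{Step 4: return to DPM.} By lemma \ref{coef}, $X$ is a diffeomorphism. Let $\mathcal J=\det\nabla X$. From \eqref{sysX}, Piola's identity and $\dv(Bu_0)=0$ we get
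$$
\pa_t\mathcal J=\dv(\mathcal JBu_0)=Bu_0\cdot\nabla\mathcal J,
$$
so $\mathcal J\equiv1$. Define $T'$ by $T'\circ X=W^\flat$. By \eqref{conj}, $v'\circ X=(u+u_0)^\flat$. Then \eqref{sysX} and \eqref{sysW} say exactly that
\begin{equation}\label{pert}
\pa_tT'+(\bar v+v')\cdot\nabla T'+v'\cdot\nabla\bar T+\nu\la^\alpha T'=0.
\end{equation}

We have $\nabla T'\circ X=(B^T\nabla_\sharp W)^\flat$, and similarly for $v'$. By \eqref{symb} and \eqref{U}, up to errors $\lesssim\ee^{1/2}b$,
$$
\nabla T'\circ X=b\,(\chi\phi')^\flat\,\bar B^T\omega,\qquad
\nabla v'\circ X=b\,(\chi\phi')^\flat\,m(\bar B^T\omega)\otimes\bar B^T\omega.
$$
Since $\chi\,|\bar B^T\omega-\xi|\lesssim\ee$, this proves i) with $q\circ X=(\chi\phi')^\flat$.

The functions $W$, $u$, $u_0$ have $\XX_{1/2}$ norm $\lesssim b/\kappa$. By lemma \ref{coef} iii), $T'$ and $v'$ are holomorphic and $\lesssim b/\kappa$ in a strip of width $P^{-C}/\kappa$. Cauchy's estimate gives the pointwise bounds in ii). The chain rule gives $\|T'\|_{H^k}\leq C_k(P^C\kappa)^kP^Cb/\kappa$, which implies the last bound in the original units. Smoothness in time follows from \eqref{pert}.\quad\eop

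\section{Singularities with a smooth source}

The result of this section is the following.

\begin{theorem}\label{forced}
Let $N\geq2$, $\Omega=\RR^N$ or $\TT^N$, $\nu\geq0$, $0\leq\alpha<1$ and $0<\beta<1-\alpha$. There exist $t_*\in(0,1)$, an odd datum $T_0\in H^\infty$ and an odd source $f\in C^\infty([0,\infty);H^\infty)$, vanishing for $t\geq t_*$, such that the solution of \eqref{eq}--\eqref{darcy} is smooth on $[0,t_*)$ and
$$
\lim_{t\to t_*}\pa_NT(0,t)=+\infty,\qquad\sup_{t<t_*}\|T(t)\|_{C^\beta}<\infty.
$$
For any given $j$ and $k$, the norm of $f$ in $C^j([0,\infty);H^k)$ can be made arbitrarily small.
\end{theorem}

\subsection{The layers}

Given $d>1$ and $0<\rho\leq1/10$, put $\eta=(d-1)\rho/10$ and $\tau=\min(\rho,\eta/C_0)$. We assume that
\begin{equation}\label{range}
\alpha d(1+\rho)+\eta<1.
\end{equation}
Let $A_0$ be large in terms of $N,\alpha,\nu,d,\rho$. For $n\geq-1$ define
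$$
A_n=A_0^{(1+\rho)^n},\qquad\mu_n=A_n^d,\qquad\ee_n=A_n^{-\eta},\qquad P_n=\lfloor A_n^\tau\rfloor,\qquad\Gamma_n=A_n^{\tau/4}.
$$
Then $\Gamma_n\leq P_n\leq\ee_n^{-1/C_0}$, and
\begin{equation}\label{par}
\mu_{n+1}=\mu_n\frac{A_{n+1}}{A_n}\ee_n^{-10},\qquad\nu\mu_{n+1}^\alpha\leq\ee_nA_n,\qquad
\frac{A_n\Gamma_{n+1}}{A_{n+1}}+\ee_n^{1/3}=o(\Gamma_{n+1}^{-2})
\end{equation}
as $A_0\to\infty$, uniformly in $n$. The last relation holds because $\Gamma_{n+1}\leq A_n^{0.275\tau}$, while $A_n/A_{n+1}$ and $\ee_n^{1/3}$ are at most $A_n^{-\tau}$.

\begin{definition}
A layer of level $n$ is a symmetric smooth solution with $f=0$, on an interval $J_n=[s_n,s_n+\Gamma_n/A_n]$, which satisfies \eqref{B1} and \eqref{B2} with $A=A_n$, $\mu=\mu_n$ and with $\vartheta$ replaced by $\Gamma_n^{-2}$.
\end{definition}

We put $\Theta_{-1}=0$, $J_{-1}=[0,1/A_{-1}]$ and $E_{-1}=1$. For $n\geq0$ we put $E_n(t)=\exp(-\frac45A_n(\max J_n-t))$.

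\begin{lemma}\label{layers}
There are nested intervals $J_{-1}\supset J_0\supset J_1\supset\cdots$, with $s_0=0$ and $s_{n+1}>s_n+1/A_n$, and solutions $\Theta_{n+1}$ on $J_n$ for $n\geq-1$, with the following properties. On $J_{n+1}$, $\Theta_{n+1}$ is a layer of level $n+1$. On all of $J_n$ it satisfies \eqref{B1} with $A_{n+1}$ and $\mu_{n+1}$. The increment $\Psi_n=\Theta_{n+1}-\Theta_n$ and its pressure $\pi_n$ satisfy on $J_n$
\begin{eqnarray}
&&|\nabla\Psi_n|+|\nabla M\Psi_n|\leq CA_{n+1},\qquad\|\Psi_n\|_{H^k}\leq C_k\mu_{n+1}^{k+1}E_n,\label{L1}\\
&&\|\Psi_n\|_{C^\beta}\leq CA_n^{1+3\eta-d(1-\beta)}\quad\hbox{if }d(1-\beta)>1,\label{L2}\\
&&\nabla^2\pi_n\leq C(A_n+A_{n+1}/P_n)E_n\,I,\label{L3}\\
&&\pa_N\Psi_n(0,t)\geq-A_n/4.\label{L4}
\end{eqnarray}
For $n\geq0$, $\Psi_n(s_n)$ is the sum of two functions of the form \eqref{seed}.
\end{lemma}

\noindent{\bf Proof.} Let $\Theta_n$ be a layer on $J_n=[t_0,t_1]$, $n\geq0$. We drop the index $n$ from $A,\mu,\ee,P,\Gamma$, and we apply proposition \ref{wave} twice on $J_n$.

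\emph{The auxiliary wave.} Take $\bar T=\Theta_n$, $\omega=e_1$, $A'=4A$, $\ell=\ee/\mu$, and a frequency $\lambda'\in P\mathbb N$ between $\mu\ee^{-3}$ and $2\mu\ee^{-3}$. Then \eqref{small} holds by \eqref{par}. Call the resulting wave $T'$. Since $\Theta_n$ is a layer, the solution of \eqref{ray} is
$$
\xi'=e_1+O(\Gamma^{-1}),\qquad b'=4Ae^{-A(t_1-t)}(1+O(\Gamma^{-1})).
$$
By i), both $|\nabla T'|$ and $|\nabla MT'|$ are at most $5Ae^{-A(t_1-t)}$, so $\bar T=\Theta_n+T'$ satisfies \eqref{B2}. By ii), it satisfies \eqref{B1} with $\mu\ee^{-5}$ in place of $\mu$. Since $m(e_1)=-e_N$,
\begin{equation}\label{shear}
\int_{J_n}\big|\nabla\bar v(0,t)+4Ae^{-A(t_1-t)}e_N\otimes e_1\big|\,dt\leq C/\Gamma.
\end{equation}

\emph{The main wave.} Over $\bar T=\Theta_n+T'$ take $\omega=e_N-2e_1$, so that $\sigma_0=4/5$ and $E=E_n$. By \eqref{shear},
$$
\xi(t)=e_N+\big(4e^{-A(t_1-t)}-2\big)e_1+O(\Gamma^{-1}).
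$$
By symmetry $\xi$ stays in the plane spanned by $e_1$ and $e_N$. The component $\xi_1$ changes sign between $t_1-1/A$ and $t_1-1/(2A)$. We let $s_{n+1}$ be one of its zeros there, so that $\xi(s_{n+1})$ is exactly vertical. We choose the constant $A'$ of this wave so that $b\xi=A_{n+1}e_N$ at time $s_{n+1}$. Then $A'\simeq A_{n+1}$.

Take $\ell=\ee^6/\mu$, and a frequency $\lambda''\in P\mathbb N$ between $\ee^2\mu_{n+1}$ and $2\ee^2\mu_{n+1}$. By \eqref{par} we have $\ee A\lambda''\ell\geq A_{n+1}/\ee$, and \eqref{small} holds with $\mu\ee^{-5}$ in place of $\mu$. We obtain a wave $T''$, and we set $\Theta_{n+1}=\Theta_n+T'+T''$. By ii), this solution satisfies \eqref{B1} with $A_{n+1}$ and $\mu_{n+1}$.

By \eqref{par} we have $|J_{n+1}|<1/(2A)$, so $J_{n+1}\subset J_n$. Since $|\dot\xi|+|\dot b|/b\leq CA$ and $m(e_N)=0$, on $J_{n+1}$ we have
$$
|b\xi-A_{n+1}e_N|+b\,|m(\xi)\otimes\xi|\leq CA\Gamma_{n+1}.
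$$
The gradients of $\bar T$ and $\bar v$ are $O(A)$. Therefore i) gives
$$
|\nabla\Theta_{n+1}-A_{n+1}q\,e_N|+|\nabla M\Theta_{n+1}|\leq C(A\Gamma_{n+1}+\ee^{1/3}A_{n+1})\leq\Gamma_{n+1}^{-2}A_{n+1}.
$$
As $|q|\leq1=q(0,t)$, $\Theta_{n+1}$ is a layer of level $n+1$.

\emph{The bounds.} Estimate \eqref{L1} follows from i) and ii). By interpolation, each wave has $C^\beta$ norm at most $C\ee^{-1/2}b\lambda^{\beta-1}$, which gives \eqref{L2}. Differentiating Darcy's law we get
\begin{equation}\label{hess}
\nabla^2p=-\nabla v-e_N\otimes\nabla T.
\end{equation}
So the auxiliary wave contributes $O(AE_n)$ to $\nabla^2\pi_n$, and the main wave contributes
$$
-bq\,\xi_N\frac{\xi\otimes\xi}{|\xi|^2}+O(\ee^{1/3}b).
$$
Since $\xi_N>0$, $q\geq-C/P$ and $\ee^{1/3}\leq1/P$, this proves \eqref{L3}. At the origin $\pa_NT'=O(A/\Gamma)$ and $\pa_NT''>0$, which gives \eqref{L4}.

\emph{The first layer.} We apply proposition \ref{wave} on $J_{-1}$ with $\bar T=0$, $A=A_{-1}$, $\Gamma=1$, $\omega=e_N$ and $A'=A_0$. The other parameters are those of the main wave for $n=-1$. Condition \eqref{B2} holds because $\vartheta\geq1$. Here $\xi=e_N$ and $b=A_0$ are constant. The estimates for the main wave show that the resulting solution $\Theta_0$ has the required properties with $s_0=0$.\quad\eop

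\smallskip

The intervals $J_n$ shrink to a point $t_*\in(0,1)$, and $s_n$ increases to $t_*$. By \eqref{L4},
\begin{equation}\label{low}
\pa_N(\Theta_n+c\Psi_n)(0,t)\geq A_n/2\qquad\hbox{for }t\in J_n,\quad0\leq c\leq1,\quad n\geq0.
\end{equation}

\subsection{Blow up}

\noindent{\bf Proof of theorem \ref{forced}.} Since $\beta<1-\alpha$, we can choose $d$ with $d(1-\beta)>1>\alpha d$. We then take $\rho$ so small that \eqref{range} holds and $1+3\eta<d(1-\beta)$.

Let $\varphi:\RR\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1/4]$ and to $1$ on $[3/4,\infty)$. Put $\varphi_n(t)=\varphi(A_n(t-s_n))$ and define
$$
T=\Theta_n+\varphi_n\Psi_n\qquad\hbox{on }[s_n,s_{n+1}],\quad n\geq0.
$$
This function is smooth on $[0,t_*)$. Since $\Theta_n$ and $\Theta_n+\Psi_n$ are exact solutions, $T$ solves \eqref{eq} with
$$
f=\varphi_n'\Psi_n-\varphi_n(1-\varphi_n)M\Psi_n\cdot\nabla\Psi_n\qquad\hbox{on }[s_n,s_{n+1}].
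$$
This expression is supported in $[s_n,s_n+1/A_n]$, where $E_n\leq Ce^{-4\Gamma_n/5}$. Summing \eqref{L1} we get $\|\Theta_n\|_{H^k}\leq C_k\mu_n^{k+1}$. We express the time derivatives of $\Theta_n$ and $\Psi_n$ by means of \eqref{eq} and \eqref{pert}, and we obtain
$$
\sup_{[s_n,s_{n+1}]}\|\pa_t^jf\|_{H^k}\leq C_{j,k}A_n^{C_{j,k}}\exp\big(-\tfrac45A_n^{\tau/4}\big),
$$
with constants independent of $n$ and $A_0$. Thus $f$, extended by zero for $t\geq t_*$, is smooth, and each of its norms tends to zero as $A_0\to\infty$. The blow up follows from \eqref{low}, and the H\"older bound follows by summing \eqref{L2}.\quad\eop

\section{Singularities without source}

We now show that the source is not needed when the order of the diffusion is small.

\begin{theorem}\label{unforced}
For each $N\geq2$ there is $\alpha_0>0$ with the following property. Let $\Omega=\RR^N$ or $\TT^N$, $\nu\geq0$ and $0\leq\alpha<\alpha_0$. Then there exist $t_*\in(0,1)$ and an odd datum $T_0\in H^\infty$ such that the solution of \eqref{eq}--\eqref{darcy} with $f=0$ is smooth on $[0,t_*)$ and
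$$
\lim_{t\to t_*}\pa_NT(0,t)=+\infty.
$$
\end{theorem}

The idea is to produce each of the small jumps $\Psi_n(s_n)$ by a change of the initial datum.

\subsection{Backward existence}

Let $\alpha\leq1/4$, and let $\bar T$ be a smooth solution with $f=0$ on $[0,t_0]$, where $t_0\leq1$. Put $g(t)=\|\nabla\bar T\|_{L^\infty}+\nu\|\nabla\la^\alpha\bar T\|_{L^\infty}$. We assume that, for some $R\geq1$ with $R^\alpha\leq P$,
\begin{eqnarray}
&&\bar T,\bar v\hbox{ are holomorphic and }|\nabla\bar T|+|\nabla\bar v|\leq P\hbox{ in the strip of width }1/R,\label{H1}\\
&&\nabla^2\bar p\leq K(t)I,\qquad K\geq0,\qquad\int_0^{t_0}K\,dt\leq\log P,\label{H2}\\
&&\int_0^{t_0}(t_0-t)\,g(t)\,dt\leq1.\label{H3}
\end{eqnarray}
The interpolation inequality
\begin{equation}\label{interp}
\|\nabla\la^\alpha T\|_{L^\infty}\leq C\|\nabla T\|_{L^\infty}^{1-\alpha}\|\nabla^2T\|_{L^\infty}^\alpha
\end{equation}
shows that $g\lesssim1$. We write $D_t=\pa_t+\bar v\cdot\nabla$. For $\Xi\geq1$ we define
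$$
\EE(t)=\exp\Big(\Xi\int_t^{t_0}\big(1+(t_0-s)g(s)\big)\,ds\Big)\leq e^{2\Xi}.
$$

\begin{lemma}\label{back}
The flow of $\bar v$ between any two times has Lipschitz constant $\lesssim1$. Moreover, let $\mathcal R(t)$ be operators of norm at most $\Xi$ on $L^2$. Then the solutions of
\begin{equation}\label{linS}
D_tS+MS\cdot\nabla\bar T=\mathcal RS
\end{equation}
satisfy $\|S(t)\|_{L^2}\lesssim\frac{\EE(t)}{\EE(t')}\|S(t')\|_{L^2}$ for $t\leq t'\leq t_0$.
\end{lemma}

\noindent{\bf Proof.} Suppose that $y,\zeta\geq0$ satisfy
\begin{equation}\label{ode}
-\dot y\leq Ky+\zeta,\qquad-\dot\zeta\leq\Xi(\zeta+gy)\qquad\hbox{on }[0,t'].
\end{equation}
Dividing both functions by $\exp\int_t^{t'}K\leq P$, we may assume $K=0$. With $Z(t)=\max_{[t,t']}\zeta$ we then have $y(t)\leq y(t')+(t_0-t)Z(t)$. Inserting this in the second inequality and using Gronwall's lemma, we get
\begin{equation}\label{gron}
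y(t)+\zeta(t)\lesssim\frac{\EE(t)}{\EE(t')}\big(\zeta(t')+\Xi y(t')\big).
\end{equation}

Let $V$ solve $\dot V=(\nabla\bar v)V$ along a trajectory. By \eqref{hess} and \eqref{eq},
$$
\dot V=-\nabla^2\bar p\,V-(V\cdot\nabla\bar T)e_N,\qquad\frac d{dt}(V\cdot\nabla\bar T)=-\nu V\cdot\nabla\la^\alpha\bar T.
$$
Thus $y=|V|$ and $\zeta=|V\cdot\nabla\bar T|$ satisfy \eqref{ode} with $\Xi=1$. So the backward flow has gradient $\lesssim1$. The same holds for its inverse, because the determinant is $1$.

For \eqref{linS} we use the displacement, as in \cite{zheng,dai}. Let $D_tV=(\nabla\bar v)V+MS$ with $V(t')=0$. Then $\dv V=0$, and hence $\int V\cdot MS=-\int V_NS$. Put $F=S+V\cdot\nabla\bar T$. Using \eqref{hess} again we find
$$
D_tF=\mathcal RS-\nu V\cdot\nabla\la^\alpha\bar T,\qquad
\frac12\frac d{dt}\|V\|_{L^2}^2=-\int V\cdot\nabla^2\bar p\,V\,dx-\int V_NF\,dx.
$$
Therefore $y=\|V\|_{L^2}$ and $\zeta=\|F\|_{L^2}$ satisfy \eqref{ode}, with $y(t')=0$. Since $\|S\|_{L^2}\leq\zeta+Py$, the claim follows from \eqref{gron}.\quad\eop

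\begin{proposition}\label{control}
There is $C_1=C_1(N)$ such that the following holds with $R'=RP^{C_1}$. Assume \eqref{H1}--\eqref{H3}. Let $\psi$ be a real function, holomorphic in the strip of width $1/R$, with
$$
\sup_{|h|<1/R}\|\psi_h\|_{L^2}\leq\varsigma\leq\exp\big(-(R')^\alpha\log^2R'\big).
$$
Then there is a smooth solution $\bar T+S$ on $[0,t_0]$, with $f=0$, such that $S(t_0)=\psi$. The functions $S$ and $MS$ are holomorphic in the strip of width $1/R'$, where their derivatives of order at most $2$ are bounded by $\varsigma^{1/2}$. Moreover $\|S\|_{H^k}\leq C_k(R')^k\varsigma^{1/2}$ for all $k$.
\end{proposition}

\noindent{\bf Proof.} Let $\ee=P^{-C_0}$, and measure both $x$ and $T$ in the unit $\ell=\ee/R$. This does not change $K$, $g$ or the first derivatives of $\bar T$ and $\bar v$. The second derivatives become $\lesssim\ee$ in the strip of width $1/(2\ee)$. The diffusion coefficient becomes $\tilde\nu=\nu\ell^{-\alpha}\lesssim\ee^{-\alpha}$.

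Let $\bar X$ be the flow of $\bar v$ with $\bar X(y,t_0)=y$. For real $y$ and $|h|<4$, the difference $V=\bar X(y+h,t)-\bar X(y,t)$ satisfies $|\dot V-\nabla\bar v(\bar X)V|\lesssim\ee|V|^2$ as long as $|V|<1/(2\ee)$. Lemma \ref{back}, Duhamel's formula and a continuity argument give $|V|\lesssim1$. The same argument for the first and second variations gives $|\nabla\bar X|\lesssim1$ and $|\nabla^2\bar X|\lesssim\ee$ in the strip of width $4$. So lemma \ref{coef} applies, and $\bar G=\nabla\bar T\circ\bar X$ has gradient $\lesssim\ee$ in that strip.

We split $\la_{\bar X}=\la^{\rm near}+\la^{\rm far}$ according to whether $|y'|<\ee$ or $|y'|\geq\ee$ in \eqref{lax}. If $\alpha=0$ we take $\la^{\rm near}=0$. For $W=S\circ\bar X$ and $u=-\Pi_{\bar B}(We_N)$, the perturbation equation \eqref{pert} reads
\begin{equation}\label{eqW}
\pa_tW+\bar G\cdot u+\tilde\nu\la^{\rm far}W=-\tilde\nu\la^{\rm near}W-\bar Bu\cdot\nabla W.
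\end{equation}
Since $\alpha\leq1/4$, the near part satisfies
$$
\|\tilde\nu\la^{\rm near}W\|_{r'}\lesssim\frac{\tilde\nu\ee^{1-\alpha}\|W\|_r}{r-r'}\lesssim\frac{\ee^{1/2}\|W\|_r}{r-r'}.
$$
In the far part, $|y'|\geq\ee$ implies $|\bar X(y+y')-\bar X(y)|\geq\ee P^{-C}$. Schur's test in the variable $x$ then gives
$$
\|\tilde\nu\la^{\rm far}\|_{L^2\to L^2}\leq\Xi:=C(RP^C\ee^{-2})^\alpha.
$$
By lemma \ref{coef}, a complex translation changes $\tilde\nu\la^{\rm far}$ by $\lesssim\tilde\nu\ee^{1-\alpha}\lesssim\ee^{1/2}$, and it changes $\bar G\cdot\Pi_{\bar B}$ by $\lesssim\ee$. In the variable $x$, the left side of \eqref{eqW} is the linear equation \eqref{linS}. By lemma \ref{back} and \eqref{duh}, its backward propagator has norm $\lesssim\EE(t)/\EE(t')$ on $\XX_r$.

Choose $C_1$ so large that $\Xi\leq C(R')^\alpha$. For large $P$, the hypothesis on $\varsigma$ shows that $e^{2\Xi}$ and the fixed powers of $R'$ which appear below are at most $\varsigma^{-1/100}$. The rescaled datum has $\|\psi\|_1\leq C\ell^{-1-N/2}\varsigma$. Hence the solution of the linear equation with this final datum has the form $\varsigma^{3/4}\EE W_*$, with $\|W_*\|_1\leq1$.

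We write $W=\varsigma^{3/4}\EE(W_*+U)$ and apply Duhamel's formula backward from $t_0$. This gives an equation for $U$ as in lemma \ref{ck}, with time reversed and with
$$
\delta\lesssim\ee^{1/2}+\varsigma^{3/4}e^{2\Xi}.
$$
So \eqref{eqW} has a real solution with $\|W\|_{1/2}+\|u\|_{1/2}\leq\varsigma^{2/3}$. By lemma \ref{coef} iii), in the original units $S$ and $MS$ are holomorphic in a strip of width $\ell P^{-C}$. This width is at least $2/R'$ after enlarging $C_1$. Cauchy's estimate and the chain rule give the stated bounds.\quad\eop

\subsection{Blow up}

\noindent{\bf Proof of theorem \ref{unforced}.} We choose
$$
d=1+10C_0,\qquad\rho=\frac1{10C_0},\qquad d_1=\max\Big(2d,\frac{2C_1}\rho\Big),\qquad\alpha_0=\frac\rho{16d_1}.
$$
These numbers depend only on $N$. We have $\eta=1/10$ and $\tau=\rho$, and \eqref{range} holds for $\alpha<\alpha_0$. We take the layers of lemma \ref{layers}. Now $P_n\simeq A_{n+1}/A_n$, so \eqref{L3} becomes
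\begin{equation}\label{L5}
\nabla^2\pi_n\leq CA_nE_nI,\qquad\hbox{where }\int_{J_n}A_nE_n\,dt\leq\frac54.
\end{equation}

Put $R_n=A_n^{d_1}$ and $\varsigma_n=e^{-\Gamma_n/2}$. At stage $n$ we shall use proposition \ref{control} with $P=A_n^2$, $R=R_n$, $t_0=s_n$ and $\psi=\Psi_n(s_n)$. Our choices give
$$
R_n\geq\mu_{n+1},\qquad R'=R_nA_n^{2C_1}\leq R_{n+1},\qquad R_{n+1}^\alpha\leq A_n^{\rho/8}=\Gamma_n^{1/2}.
$$
By the explicit formula \eqref{seed},
$$
\sup_{|h|<1/R_n}\|\psi_h\|_{L^2}\leq A_n^Ce^{-4\Gamma_n/5}\leq\varsigma_n.
$$
So the hypothesis on $\psi$ holds with $\varsigma=\varsigma_n$ if $A_0$ is large.

We construct solutions $U_n$ on $[0,s_n]$, $n\geq1$, with $f=0$ and $U_n(s_n)=\Theta_n(s_n)$. Let $U_1=\Theta_1$ on $[0,s_1]$. Given $U_n$, let $S_n$ be the correction from proposition \ref{control} with $\bar T=U_n$, and define
$$
U_{n+1}=U_n+S_n\ \hbox{ on }[0,s_n],\qquad U_{n+1}=\Theta_{n+1}\ \hbox{ on }[s_n,s_{n+1}].
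$$
The two solutions agree at $s_n$, so $U_{n+1}$ is a smooth solution.

It remains to check \eqref{H1}--\eqref{H3} for $U_n$. By construction,
\begin{equation}\label{Un}
U_n=\Theta_{j+1}+\sum_{j<i<n}S_i\qquad\hbox{on }[s_j,s_{j+1}],\quad0\leq j<n.
\end{equation}
In the strip of width $1/R_n$, the sum and its velocity have derivatives of order at most $2$ bounded by $\sum_i\varsigma_i^{1/2}$. This is as small as we wish when $A_0$ is large. By \eqref{L1} and \eqref{B1}, the gradients of $\Theta_{j+1}$ and $M\Theta_{j+1}$ are at most $CA_{j+1}\leq CA_n$ in the same strip. This proves \eqref{H1}.

By \eqref{hess} and \eqref{L5} we can take $K=1+C\sum_{i=-1}^jA_iE_i$ on $[s_j,s_{j+1}]$. Then
$$
\int_0^{s_n}K\,dt\leq C(n+1)\leq2(1+\rho)^n\log A_0=\log A_n^2,
$$
which is \eqref{H2}. Finally, on $[s_j,s_{j+1}]$ we have $s_n-t\leq\Gamma_j/A_j$, and $g\leq CA_{j+1}\mu_{j+1}^\alpha$ by \eqref{interp}. Hence
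$$
\int_0^{s_n}(s_n-t)\,g\,dt\leq C\sum_{j\geq0}\frac{\Gamma_j^2A_{j+1}\mu_{j+1}^\alpha}{A_j^2}\leq C\sum_{j\geq0}A_j^{-1/2}\leq1,
$$
which is \eqref{H3}. This completes the induction.

For every $k$ the series $\sum_nR_{n+1}^k\varsigma_n^{1/2}$ converges. So $U_n$ converges in $C([0,s_j];H^k)$ for all $j$ and $k$. The limit $T$ is a smooth solution on $[0,t_*)$ with $f=0$, and in particular $T_0=T(0)\in H^\infty$. The datum is odd: each $U_n$ is odd, because the iteration that defines $S_n$ preserves oddness. By \eqref{Un} and \eqref{low},
$$
\pa_NT(0,t)\geq A_j/2-1\qquad\hbox{for }t\in[s_j,s_{j+1}],
$$
and the theorem follows.\quad\eop

\begin{remark}
We expect theorem \ref{unforced} to hold for all $\alpha<1$, but the proof does not give this. Running a perturbation of frequency $R$ backward against the diffusion costs a factor of about $\exp(\nu R^\alpha)$. This factor must be compensated by the amplification $\exp(\frac45\Gamma_n)$ of one layer, and $\Gamma_n$ is only a small power of the frequency. This comparison is what limits $\alpha_0$, and we have not tried to optimize its value.
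\end{remark}

\end{document}
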